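\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defi}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\Lap}{\mathcal{L}}
\newcommand{\rot}{\intercal}
\newcommand{\eps}{\varepsilon}
\newcommand{\ce}{\mathrm{e}}
\newcommand{\cut}{\mathrm{cut}}
\newcommand{\TV}{\mathrm{TV}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\one}{\mathbf{1}}

\title{\textbf{An Entropy-Based Lower Bound for\\ Vertex Cut Sparsification}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $G$ be an undirected graph with edge capacities and a set $T$ of $k$ terminals. A graph $H$ containing $T$ is a \emph{vertex cut sparsifier of quality $Q$} if
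\[
\cut_G(S)\le \cut_H(S)\le Q\cdot\cut_G(S)
\]
for every $S\subseteq T$, where $\cut(S)$ is the least capacity of a cut separating $S$ from $T\setminus S$. The spectral version of this problem always has a solution of quality $1+\eps$ with $O(k/\eps^2)$ edges. For cuts, it has been open whether constant quality can be achieved with $\mathrm{poly}(k)$ vertices.

We show that it cannot. We construct a graph with $k$ terminals for which every sparsifier of quality $Q$ has
\[
\exp\left(\Omega\left(\frac{\log^2k}{Q^4(\log\log k)^2}\right)\right)
\]
vertices. Nothing is assumed about how the sparsifier is built. We also show that quality $1+\eps$ requires size $2^{\Omega(\min\{k,1/\eps^2\})}$, for graphs and for arbitrary data structures alike. The main proof has three parts: (1) a graph, built from a hyperplane arrangement, whose terminal cuts contain a copy of $\ell_\infty^D$; (2) a reduction from any sparsifier of this graph to a reversible random walk that carries a function of high energy; (3) an upper bound on that energy in terms of the entropy of the walk.
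\end{abstract}

\section{Introduction}

The aim of graph sparsification is to replace a graph by a much smaller one that answers the same questions approximately. When only edges are removed, the problem is well understood. Bencz\'ur and Karger~\cite{BK96} introduced cut sparsifiers, and Spielman and Teng~\cite{ST11} introduced the stronger spectral sparsifiers. Batson, Spielman and Srivastava~\cite{BSS} proved that $O(n/\eps^2)$ edges suffice for both notions on $n$ vertices. Lee and Sun~\cite{LS17} reached this size in nearly-linear time for constant $\eps$.

In many applications only a set $T$ of $k$ \emph{terminals} is ever queried, and one would like a size that depends on $k$ alone. For spectral sparsification this is easy. The least Laplacian energy of a function with prescribed values on $T$ is the quadratic form of the Schur complement, which is the Laplacian of a graph on $T$. By the results above, this graph can be replaced by one with $O(k/\eps^2)$ edges. The argument says nothing about cuts, since the function of least energy is not the indicator of a minimum cut.

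Formally, let $G$ be an undirected graph with non-negative edge capacities. For $S\subseteq T$, let $\cut_G(S)$ be the least capacity of a cut that has $S$ on one side and $T\setminus S$ on the other. An undirected graph $H$ with $T\subseteq V(H)$ is a \emph{vertex cut sparsifier of quality $Q$}, or simply a \emph{sparsifier}, if
\[
\cut_G(S)\le \cut_H(S)\le Q\cdot\cut_G(S)\qquad\text{for all }S\subseteq T.
\]
The vertices of $H$ outside $T$ are called \emph{Steiner vertices}. Moitra~\cite{Moi09} showed that polylogarithmic quality is possible without Steiner vertices, and constant quality is known to be impossible in that case~\cite{CLLM,MM16}. On the other hand, quality $1$ is possible with $2^{2^k}$ vertices~\cite{HKNR}. A central question of the area is whether polynomially many Steiner vertices are enough for constant quality, or even for quality $1+\eps$; see~\cite{Chu12,AGK,CT24a,CT25} for work on this question and on its version for flows.

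We give a negative answer for every constant quality.

\begin{thm}\label{thm:main}
There is a constant $c>0$ with the following property. For every sufficiently large $k$ there is a graph $G$ with $k$ terminals such that, for every $Q\ge1$, every sparsifier of $G$ of quality $Q$ has at least
\[
\exp\left(\frac{c\,\log^2k}{Q^4(\log\log k)^2}\right)
\]
vertices.
\end{thm}

Thus constant quality requires $k^{\Omega(\log k/(\log\log k)^2)}$ vertices, and a sparsifier of polynomial size must have quality $\Omega\big((\log k)^{1/4}/(\log\log k)^{1/2}\big)$. The sparsifier in Theorem~\ref{thm:main} is an arbitrary graph; it need not be a minor or a contraction of $G$. Every multicommodity flow sparsifier is a cut sparsifier of the same quality~\cite{LM10}, so the theorem applies to flow sparsifiers as well.

For quality close to $1$, a related construction gives an exponential bound, and this bound holds for every way of storing the cut values.

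\begin{thm}\label{thm:eps}
Let $\rho=\min\{k,1/\eps^2\}$ be sufficiently large. There is a graph with $k$ terminals for which every sparsifier of quality $1+\eps$ has $2^{\Omega(\rho)}$ vertices. Moreover, any encoding of $k$-terminal graphs from which a number in $[\cut_G(S),(1+\eps)\cut_G(S)]$ can be recovered for every $S\subseteq T$ uses $2^{\Omega(\rho)}$ bits on some graph.
\end{thm}

In particular, no representation of size $\mathrm{poly}(k/\eps)$ exists, and exponential size is already needed at $\eps=1/\sqrt k$.

\subsection{Related work}

For edge sparsification, the running time of~\cite{LS17} was improved by Jambulapati, Reis and Tian~\cite{JRT} and by Vaughn~\cite{Vau26}. Reis and Rothvoss~\cite{RR26} recently proved that every $n$-dimensional subspace of $\ell_1$ has a sparsifier of size $O(n/\eps^2)$. Minimising over the non-terminal vertices produces a \emph{quotient} of such a subspace, and our results show that these quotients behave very differently.

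Without Steiner vertices, quality $O(\log k/\log\log k)$ is achievable~\cite{Moi09,LM10,CLLM,EGK,MM16}, and Makarychev and Makarychev~\cite{MM16} proved a lower bound of $\Omega(\sqrt{\log k}/\log\log k)$. Exact sparsifiers may need $2^{\Omega(k)}$ vertices, as shown by Krauthgamer and Rika~\cite{KR13} and by Khan and Raghavendra~\cite{KR14}. Suppose that the capacities are integers and that the edges at the terminals have total capacity $C$. Then Chuzhoy~\cite{Chu12} obtained constant quality with $O(C^3)$ vertices, and Kratsch and Wahlstr\"om~\cite{KW} obtained quality $1$ with the same size. Quality $1+\eps$ and size $\mathrm{poly}(k/\eps)$ are possible for quasi-bipartite graphs~\cite{AGK,JLLS} and for planar graphs~\cite{CT25}.

The results closest to ours concern sparsifiers obtained by contracting vertices of $G$. Chen and Tan~\cite{CT25} showed that such cut sparsifiers of quality $1+\eps$ may need $k^{\widetilde\Omega(1/\eps)}$ vertices. For the corresponding flow problem, and for the related $0$-extension problem, super-constant lower bounds on the quality are known when the size is $k\cdot2^{(\log k)^{a}}$ for a small constant $a>0$~\cite{CT24b,CTY}. To our knowledge, no superpolynomial lower bound was known for general sparsifiers of any fixed quality $Q>1$.

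Our proofs borrow three ideas. Placing the terminals on a net of a finite-dimensional space goes back to the extension lower bound of Johnson and Lindenstrauss~\cite{JL84}, which was brought to vertex sparsification in~\cite{MM16}. Modelling surfaces by cuts in the dual graph of a cell complex is an idea of Sullivan~\cite{Sul90}. Bounding the gradient of the heat kernel by an entropy increment follows Erschler and Karlsson~\cite{EK10} and Benjamini et al.~\cite{BDKY}. The way we use this bound is inspired by Kleiner's theorem~\cite{Kle10} that slow growth allows few harmonic functions. None of these results is used as a black box.

\subsection{Organisation}

Section~\ref{sec:pre} collects notation and basic facts about cuts and heat kernels. Section~\ref{sec:overview} describes the constructions, states the main lemmas and derives both theorems from them. The lemmas are proved in Section~\ref{sec:details}.

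\section{Preliminaries}\label{sec:pre}

\subsection{Terminal cuts}

For a graph $G=(V,E,w)$ with terminals $T$, a function $y\colon V\to\R$ and a vector $x\in\R^T$, define
\[
\TV_G(y)=\sum_{\{u,v\}\in E}w_{uv}\,|y(u)-y(v)|,\qquad
N_G(x)=\min\{\TV_G(y):\ y|_T=x\}.
\]

\begin{lem}\label{lem:coarea}
If $H$ is a sparsifier of $G$ of quality $Q$, then $N_G(x)\le N_H(x)\le Q\cdot N_G(x)$ for all $x\in\R^T$.
\end{lem}

\begin{proof}
It suffices to show that $N_G(x)=\int_\R\cut_G(\{p\in T:x(p)>\lambda\})\,\mathrm d\lambda$ in every graph. For any extension $y$ of $x$, the value $\TV_G(y)$ is the integral of the capacities of the cuts $\{y>\lambda\}$. This gives one inequality. For the other, let $\lambda_0<\dots<\lambda_r$ be the values of $x$. Let $X_j$ be the side of a minimum cut that contains exactly the terminals with $x(p)\ge\lambda_j$. Then $y=\lambda_0+\sum_{j\ge1}(\lambda_j-\lambda_{j-1})\one_{X_j}$ extends $x$, and $\TV_G(y)$ is at most the integral.
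\end{proof}

\subsection{Graph Laplacian and heat kernel}

A \emph{network} is a finite connected graph $(V,E)$ without loops, together with lengths $\ell_e>0$, weights $\omega_e>0$ and a probability measure $\pi$ on $V$ such that
\begin{equation}\label{eq:network}
\pi(u)\ge\frac12\sum_{e\ni u}\omega_e\qquad\text{for all }u\in V.
\end{equation}
In particular $\sum_e\omega_e\le1$. For an edge $e=\{u,v\}$ we write $\partial f(u,v)=(f(v)-f(u))/\ell_e$. We write $\partial f(e)$ when the orientation does not matter. Let
\[
\langle f,g\rangle=\sum_u\pi(u)f(u)g(u),\qquad
\En(f,g)=\sum_e\omega_e\,\partial f(e)\,\partial g(e),
\]
and put $\|f\|^2=\langle f,f\rangle$ and $\En(f)=\En(f,f)$. For functions with values in vectors or matrices, these quantities are summed over the coordinates.

The Laplacian $\Lap$ of the network is defined by $\langle\Lap f,g\rangle=\En(f,g)$, and its \emph{heat kernel} is $P_t=\exp(-t\Lap)$. For $t>0$ this is a stochastic matrix with positive entries, and $\pi(u)P_t(u,z)=\pi(z)P_t(z,u)$. Expanding $f$ in the eigenvectors of $\Lap$ gives $\En(P_{2t}f,f)=\En(P_tf)$ and
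\begin{gather}
\En(P_tf)\le\min\left\{\En(f),\ \|f\|^2/t\right\},\qquad \|\Lap P_tf\|^2\le\En(f)/t,\label{eq:H1}\\
\|f-P_tf\|^2\le t\,\En(f),\qquad \|f\|^2-\|P_tf\|^2\le2t\,\En(f),\label{eq:H2}\\
\sum_{u,z}\pi(u)P_t(u,z)\,|f(u)-f(z)|^2=2\langle f-P_tf,f\rangle\le2t\,\En(f).\label{eq:H3}
\end{gather}

\subsection{Other notation}

We write $\E_\sigma$ for the average over all $\sigma\in\{\pm1\}^D$. The symbol $|\cdot|$ denotes the Euclidean norm of a vector and the Frobenius norm of a matrix. For symmetric matrices, $A\preceq B$ means that $B-A$ is positive semidefinite. For a real number $a$ we put $a_+=\max\{a,0\}$.

\section{Overview of our proof}\label{sec:overview}

We construct a graph $G_D$ whose terminals are points of $\R^D$ and which has two properties. Each coordinate function $x_i(p)=p_i$ satisfies $N_{G_D}(x_i)\ge1/4$. Each signed sum $x_\sigma=\sum_i\sigma_ix_i$ satisfies $N_{G_D}(x_\sigma)\le3$. By convexity, $N_{G_D}$ is then equivalent to the norm of $\ell_\infty^D$ on linear functions.

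A graph $H$ without Steiner vertices cannot imitate this. In such a graph $N_H$ is a sum of absolute values of linear forms, so Khintchine's inequality gives $\E_\sigma N_H(x_\sigma)=\Omega\big(D^{-1/2}\sum_iN_H(x_i)\big)$, and hence $Q=\Omega(\sqrt D)$. Steiner vertices break this argument, because the best extension of $x_\sigma$ need not be linear in $\sigma$. We will show that $\ce^{\Omega(D^2/Q^4)}$ of them are needed, whereas $G_D$ has only $\ce^{O(D\log D)}$ terminals.

\subsection{A graph built from hyperplanes}

Let $D\ge2$, $q=2\lceil\sqrt D\rceil$ and $\Omega_D=[-1/2,1/2]^D$. The hyperplanes
\[
\{\xi\in\R^D:\ \sigma^\rot\xi=j\},\qquad\sigma\in\{\pm1\}^D,\ j\in\mathbb Z,
\]
divide $\Omega_D$ into convex \emph{cells}. Separately, we divide $\Omega_D$ into $q^D$ equal cubes of side $1/q$, and denote the cube with centre $p$ by $\Box_p$.

\begin{defi}
The terminals of $G_D$ are the $q^D$ centres $p$, and the other vertices are the cells. Two cells that share a facet of $(D-1)$-dimensional volume $a$ are joined by an edge of capacity $a/\sqrt D$. A terminal $p$ and a cell $C$ are joined by an edge of capacity $\mathrm{vol}(\Box_p\cap C)$ whenever this volume is positive.
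\end{defi}

\begin{lem}\label{lem:graph}
The graph $G_D$ is connected and has $\ce^{O(D^2)}$ vertices. Moreover:
\begin{enumerate}
\item For every $\sigma\in\{\pm1\}^D$, the function $x_\sigma(p)=\sigma^\rot p$ satisfies $N_{G_D}(x_\sigma)\le3$.
\item For every $i\in[D]$ and $x\in\R^T$, we have $N_{G_D}(x)\ge|T|^{-1}\sum_{p\in T}\sgn(p_i)\,x(p)$.
\end{enumerate}
\end{lem}

\subsection{From a sparsifier to a random walk}

In a sparsifier of quality $Q$, every $x_\sigma$ has an extension $y_\sigma$ of total variation at most $3Q$. We use these extensions to give lengths to the edges: the length of an edge is essentially the average change of $y_\sigma$ across it. This leads to the following notion.

\begin{defi}
A family of functions $y_\sigma\colon V\to[-D/2,D/2]$ on a network, indexed by $\sigma\in\{\pm1\}^D$, is \emph{admissible} if $\E_\sigma|\partial y_\sigma(e)|\le1$ for every edge $e$. Its \emph{linear part} is the function $Y\colon V\to\R^D$ given by $Y(u)=\E_\sigma[y_\sigma(u)\,\sigma]$.
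\end{defi}

For the family coming from a sparsifier, $Y(p)=p$ at every terminal. Running the heat flow for a short time hardly changes these values. The second part of Lemma~\ref{lem:graph} then forces every coordinate of $P_tY$ to have large energy.

\begin{lem}\label{lem:reduction}
Let $D$ be sufficiently large, $1\le Q\le D^{1/4}$ and $L\ge4\ln D$. Suppose that $G_D$ has a sparsifier of quality $Q$ with $n$ vertices. Then there is a network with at most $n^2\ce^{5L}$ vertices and all lengths at most $\ce^{-4L}$, and an admissible family on it, whose linear part satisfies
\[
\En(P_tY)\ge\frac{D}{1600\,Q^2}\qquad\text{for all }0<t\le\ce^{-L}.
\]
\end{lem}

\subsection{Bounding the energy by the entropy}

The next lemma is the core of the proof. It makes no reference to terminals or cuts.

\begin{lem}\label{lem:entropy}
Let $D\ge3$ and $L\ge4\ln D$. Consider a network with $N$ vertices and all lengths at most $\ce^{-4L}$, and an admissible family on it with linear part $Y$. Then there is $t\in[\ce^{-2L},\ce^{-L}]$ such that
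\[
\En(P_tY)\le123\left(L+\frac{\ln N}{L}\right).
\]
\end{lem}

The idea is as follows. The entropy of the random walk never exceeds $\ln N$. Hence, among the $L$ time scales available, there is one at which the entropy grows by at most $d=\ln N/L$. At this scale the network resembles a space of dimension $d$, in the sense that the gradient of $P_{2t}Y$ stays close to a low-dimensional subspace. This subspace varies slowly, so it is determined by the approximate position of the walk.

Now choose an edge and a vector $\sigma$ in proportion to the change of $y_\sigma$ across the edge. The energy $\En(P_tY)$ is bounded by the correlation between $\sigma$ and the gradient on this edge. After a negligible part is discarded, the approximate position reveals only $O(L)$ bits about $\sigma$. Such a vector cannot be strongly correlated with the subspace, and this bounds the energy by $O(L+d)$.

The three lemmas give the main result.

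\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $D$ be the largest integer with $(2\lceil\sqrt D\rceil)^D\le k$, so that $D=\Theta(\log k/\log\log k)$. Let $G$ be $G_D$ together with enough isolated terminals to make $k$ in total. In any sparsifier of $G$, one connected component contains all terminals of $G_D$ and no others, and this component is a sparsifier of $G_D$. So it suffices to show that a sparsifier of $G_D$ of quality $Q$ has $n\ge\exp(10^{-12}D^2/Q^4)$ vertices.

If $Q>D^{1/4}$, this follows from $n\ge q^D\ge\ce^D$. Otherwise let $L=D/(10^6Q^2)$. Then $L\ge10^{-6}\sqrt D\ge4\ln D$ for large $D$. Lemmas~\ref{lem:reduction} and~\ref{lem:entropy} give a number $N\le n^2\ce^{5L}$ with
\[
625\,L=\frac{D}{1600\,Q^2}\le123\left(L+\frac{\ln N}{L}\right).
\]
Hence $4L^2\le\ln N\le2\ln n+5L$, and so $\ln n\ge L^2$.
\end{proof}

\subsection{Quality close to one}

For Theorem~\ref{thm:eps} we keep only a chosen set of hyperplanes, and attach the terminals so that $2D$ of them suffice. The terminal cuts then reveal which hyperplanes were chosen.

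\begin{lem}\label{lem:code}
For every $D\ge2$ there are a set $T$ of $2D$ terminals, an index set $\mathcal C$ with $|\mathcal C|\ge\ce^{D/8}/2$, and subsets $S_\sigma\subseteq T$ for $\sigma\in\mathcal C$, with the following property. Let $a=D/\sqrt{2\pi}$. For every $\mathcal A\subseteq\mathcal C$ there is a graph $G_{\mathcal A}$ with terminals $T$ such that
\[
\cut_{G_{\mathcal A}}(S_\sigma)=a\quad\text{if }\sigma\in\mathcal C\setminus\mathcal A,\qquad
\cut_{G_{\mathcal A}}(S_\sigma)\le\Big(1-\frac1{2\sqrt D}\Big)a\quad\text{if }\sigma\in\mathcal A.
\]
\end{lem}

\begin{proof}[Proof of Theorem~\ref{thm:eps}]
Let $D=\lfloor\min\{k/2,\,1/(16\eps^2)\}\rfloor$, so that $D=\Theta(\rho)$ and $\eps\le1/(4\sqrt D)$. Add isolated terminals to the graphs of Lemma~\ref{lem:code} to make $k$ in total. An estimate of $\cut_{G_{\mathcal A}}(S_\sigma)$ as in the theorem is at least $a$ if $\sigma\notin\mathcal A$. If $\sigma\in\mathcal A$, it is at most $(1-1/(4\sqrt D))a$, which is at most $a-1$ for large $D$. The estimates therefore determine $\mathcal A$. So the $2^{|\mathcal C|}$ graphs have distinct encodings, and one of these has at least $|\mathcal C|$ bits.

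Now suppose that every $G_{\mathcal A}$ has a sparsifier of quality $1+\eps$ with at most $n$ vertices. Reduce each capacity larger than $D$ to $D$. This changes none of the values $\cut(S_\sigma)$, since they are smaller than $D$. Then round each capacity down to a multiple of $1/n^2$, which lowers each cut by at most $1/2$. The rounded graph still determines $\mathcal A$, and there are at most $(Dn^2+1)^{n^2}$ rounded graphs. Hence $n^2\log_2(Dn^2+1)\ge\ce^{D/8}/2$, which gives $n=2^{\Omega(D)}$.
\end{proof}

\subsection{Further discussion}

We add three comments before turning to the proofs.
\begin{itemize}
\item Lower bounds for contractions can use the structure of $G$ to restrict the sparsifier. Here the sparsifier may be unrelated to $G$. The proof therefore builds its geometry inside the sparsifier, from the functions $y_\sigma$, and uses $G_D$ only through the two inequalities of Lemma~\ref{lem:graph}.
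\item The graph $G_D$ has $\ce^{O(D^2)}$ vertices and is its own sparsifier. For constant $Q$, our bound on $\ln n$ is thus tight for this graph up to a constant factor. Equivalently, every constant-quality sparsifier of $G_D$ has $|V(G_D)|^{\Omega(1)}$ vertices.
\item We do not determine the worst-case size for constant quality. It lies between the quasi-polynomial bound of Theorem~\ref{thm:main} and the doubly exponential bound of~\cite{HKNR}. It also remains open whether data structures other than graphs can achieve constant quality with polynomial size.
\end{itemize}

\section{Detailed analysis}\label{sec:details}

\subsection{Analysis of the graph $G_D$}

\begin{proof}[Proof of Lemma~\ref{lem:graph}]
The cells are connected to one another through their facets, and each terminal is adjacent to a cell. At most $h=2^D(D+1)$ of the hyperplanes meet $\Omega_D$, so there are at most $(h+1)^D=\ce^{O(D^2)}$ cells.

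Every facet shared by two cells has a unit normal of the form $\sigma/\sqrt D$. Consequently, for every $i$:
\begin{quote}
$(*)$ the capacity of the edge between two cells equals the volume of the projection of their common facet along the $i$-th coordinate direction.
\end{quote}
For $\xi\in\Omega_D$, let $C(\xi)$ be the cell and $p(\xi)$ the centre of the cube that contain $\xi$. These are defined almost everywhere. For any $y\colon V(G_D)\to\R$, the edges at the terminals contribute exactly
\begin{equation}\label{eq:attach}
\int_{\Omega_D}\big|y(C(\xi))-y(p(\xi))\big|\,\mathrm d\xi
\end{equation}
to $\TV_{G_D}(y)$. By $(*)$, the edges between cells contribute the average, over the lines through $\Omega_D$ in the $i$-th direction, of the variation of $y(C(\xi))$ along the line.

For the first statement, extend $x_\sigma$ by $y(C(\xi))=\lfloor\sigma^\rot\xi\rfloor$, which is constant on each cell. Along a line in a coordinate direction, $\sigma^\rot\xi$ runs through an interval of length $1$. So $y(C(\xi))$ has exactly one jump on almost every line, and this jump has size $1$. The edges between cells therefore contribute $1$. For uniform $\xi$, the coordinates of $\xi-p(\xi)$ are independent and uniform on $[-1/(2q),1/(2q)]$. Hence~\eqref{eq:attach} is at most
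\[
1+\int_{\Omega_D}\big|\sigma^\rot(\xi-p(\xi))\big|\,\mathrm d\xi\le1+\sqrt{\frac{D}{12q^2}}\le2.
\]

For the second statement, let $y$ be any extension of $x$. On a line in the $i$-th direction, the integral of $\sgn(\xi_i)\,y(C(\xi))$ is at most the variation of $y(C(\xi))$ along the line. So $\int_{\Omega_D}\sgn(\xi_i)\,y(C(\xi))\,\mathrm d\xi$ is at most the contribution of the edges between cells. Since $q$ is even, $\sgn(\xi_i)=\sgn(p_i)$ almost everywhere on $\Box_p$. Therefore
\[
\frac1{|T|}\sum_{p\in T}\sgn(p_i)\,x(p)=\int_{\Omega_D}\sgn(\xi_i)\,y(p(\xi))\,\mathrm d\xi.
\]
The two integrals differ by at most~\eqref{eq:attach}, so the left-hand side is at most $\TV_{G_D}(y)$.
\end{proof}

\subsection{Analysis of the reduction}

\begin{proof}[Proof of Lemma~\ref{lem:reduction}]
Let $H$ be the sparsifier, with capacities $w_e$. We delete loops and edges of capacity zero, merge parallel edges, and keep only the component that contains the terminals. By Lemmas~\ref{lem:coarea} and~\ref{lem:graph}, each $x_\sigma$ has an extension $y_\sigma$ to $H$ with $\TV_H(y_\sigma)\le3Q$. Truncation does not increase the total variation, so we may assume that $|y_\sigma|\le D/2$.

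Let $\tau=\min\{1,1/\sum_ew_e\}$, and give the edge $e=\{u,v\}$ the length
\[
\ell_e=\E_\sigma|y_\sigma(u)-y_\sigma(v)|+\tau.
\]
Then $0<\ell_e\le D+1$ and $\sum_ew_e\ell_e\le3Q+1$.

Replace each edge by a path of $\lceil(D+1)\ce^{4L}\rceil\le\ce^{5L}$ edges. These have the same capacity as the old edge and share its length equally. Extend each $y_\sigma$ linearly along the paths. The new graph $H'$ has at most $n^2\ce^{5L}$ vertices, and all its lengths are at most $\ce^{-4L}$. The sum $\sum_ew_e\ell_e$ is unchanged, and $\E_\sigma|\partial y_\sigma(e)|\le1$ on every edge. Subdividing edges does not change $N_H$. So Lemmas~\ref{lem:coarea} and~\ref{lem:graph} give, for every function $f$ on $H'$ and every $i$,
\begin{equation}\label{eq:dual}
\frac1{|T|}\sum_{p\in T}\sgn(p_i)f(p)\le\TV_{H'}(f).
\end{equation}

We turn $H'$ into a network by setting
\[
W=1+\sum_ew_e\ell_e\le5Q,\qquad
\omega_e=\frac{w_e\ell_e}{W},\qquad
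\pi(u)=\frac12\sum_{e\ni u}\omega_e+\frac{\one_T(u)}{W\,|T|}.
\]
The family $(y_\sigma)$ is admissible. By the Cauchy--Schwarz inequality, every function $f$ satisfies
\begin{equation}\label{eq:cs}
\TV_{H'}(f)=W\sum_e\omega_e|\partial f(e)|\le W\sqrt{\En(f)},\qquad
\frac1{|T|}\sum_{p\in T}|f(p)|\le W\|f\|.
\end{equation}

Fix $i$ and $t\le\ce^{-L}$. At a terminal we have $Y_i(p)=\E_\sigma[\sigma_i\,\sigma^\rot p]=p_i$, and the average of $|p_i|$ over $T$ is $1/4$. Admissibility gives $|\partial Y_i|\le1$, so $\En(Y_i)\le1$. By~\eqref{eq:H2} it follows that $\|Y_i-P_tY_i\|\le\sqrt t\le D^{-2}$. Applying~\eqref{eq:dual} to $P_tY_i$ and using~\eqref{eq:cs}, we obtain
\[
\frac14=\frac1{|T|}\sum_{p\in T}\sgn(p_i)Y_i(p)\le W\sqrt{\En(P_tY_i)}+WD^{-2}.
\]
For large $D$ we have $WD^{-2}\le1/8$. Hence $\En(P_tY_i)\ge1/(64W^2)\ge1/(1600Q^2)$, and summing over $i$ proves the lemma.
\end{proof}

\subsection{Analysis of the entropy bound}

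In this subsection we work in the setting of Lemma~\ref{lem:entropy}, and put $d=\ln N/L$. We first choose the time $t$. For an edge $e=\{u,v\}$, define
\[
\mu_e(x)=\frac{P_t(u,x)+P_t(v,x)}2,\qquad
J_e=\frac1{\ell_e^2}\sum_{x\in V}\frac{\big(P_t(v,x)-P_t(u,x)\big)^2}{\mu_e(x)}.
\]
The number $J_e$ is a discrete Fisher information of the heat kernel along $e$.

\begin{lem}\label{lem:time}
There is $t\in[\ce^{-2L},\ce^{-L}]$ such that $\sum_e\omega_eJ_e\le d/t$.
\end{lem}

\begin{proof}
Consider the average entropy
\[
h(t)=-\sum_{u,x}\pi(u)P_t(u,x)\ln P_t(u,x)\in[0,\ln N].
\]
For each $x$, the function $f_x(u)=P_t(u,x)/\pi(x)$ satisfies $\frac{\mathrm d}{\mathrm dt}f_x=-\Lap f_x$ and $\langle f_x,1\rangle=1$. We have $h(t)=-\sum_x\pi(x)\big(\ln\pi(x)+\langle f_x,\ln f_x\rangle\big)$, and therefore
\[
h'(t)=\sum_x\pi(x)\,\En(f_x,\ln f_x)
=\sum_{e=\{u,v\}}\frac{\omega_e}{\ell_e^2}\sum_x\big(P_t(v,x)-P_t(u,x)\big)\ln\frac{P_t(v,x)}{P_t(u,x)}.
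\]
Since $(a-b)\ln(a/b)\ge2(a-b)^2/(a+b)$ for $a,b>0$, this is at least $\sum_e\omega_eJ_e$. On the interval $[\ce^{-2L},\ce^{-L}]$, the integral of $h'(t)$ is at most $\ln N$ and the integral of $1/t$ is $L$. So $t\,h'(t)\le d$ at some point of the interval.
\end{proof}

We fix this $t$ and use the notation
\[
A=P_tY,\qquad \bar A=P_tA,\qquad \Psi=\partial\bar A,\qquad \kappa^2=\En(A),\qquad s=\ce^{-8L},\qquad\Lambda=D^2/s.
\]
Our goal is to bound $\kappa^2$, and we may assume that $\kappa\ge1$. Bessel's inequality gives $|Y(u)|^2\le\E_\sigma y_\sigma(u)^2$, so $|Y|$, $|A|$ and $|\bar A|$ are at most $D/2$ everywhere. By~\eqref{eq:H1},
\begin{equation}\label{eq:psi}
\sum_e\omega_e|\Psi(e)|^2=\En(\bar A)\le\kappa^2,\qquad\|\Lap\bar A\|^2\le\kappa^2/t.
\end{equation}

Next we describe where each function $y_\sigma$ varies. Below, $(u,v)$ ranges over both orientations of every edge. Let
\[
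g_\sigma(u)=\frac1{\pi(u)}\sum_{v}\frac{\omega_{uv}}2\,|\partial y_\sigma(u,v)|,\qquad
B_\sigma=\{z\in V:\ (P_sg_\sigma)(z)>\Lambda\}.
\]
Admissibility and~\eqref{eq:network} give $\E_\sigma g_\sigma(u)\le1$ for every $u$. Markov's inequality then gives
\begin{equation}\label{eq:bad}
\E_\sigma\,\pi(B_\sigma)\le1/\Lambda.
\end{equation}
We define two measures, on triples $(u,v,z)$ and on quadruples $(u,v,z,\sigma)$:
\[
\nu_0(u,v,z)=\frac{\omega_{uv}}2\,P_s(u,z),\qquad
\nu(u,v,z,\sigma)=2^{-D}\,\nu_0(u,v,z)\,|\partial y_\sigma(u,v)|\,\one[z\notin B_\sigma].
\]
The vertex $z$ plays the role of the approximate position of the edge. We will use three properties of these measures.
\begin{enumerate}
\item[(a)] $\sum_\sigma\nu(u,v,z,\sigma)\le\nu_0(u,v,z)$, by admissibility.
\item[(b)] $\sum_z\nu_0(u,v,z)=\omega_{uv}/2$ and $\sum_v\nu_0(u,v,z)\le\pi(u)P_s(u,z)$. In particular, $\nu_0$ has total mass at most $1$.
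\item[(c)] By reversibility, $\sum_{u,v}\nu(u,v,z,\sigma)=2^{-D}\pi(z)\,r_z(\sigma)$, where
\[
r_z(\sigma)=(P_sg_\sigma)(z)\,\one[z\notin B_\sigma].
\]
This function satisfies $0\le r_z\le\Lambda$ and $\E_\sigma r_z(\sigma)\le1$.
\end{enumerate}
Property (c) says that $z$ reveals little about $\sigma$. It was obtained by discarding the sets $B_\sigma$, and the next lemma shows that this costs little energy.

\begin{lem}\label{lem:discard}
We have $\kappa^2\le\kappa+\int|\sigma^\rot\Psi(u,v)|\,\mathrm d\nu$.
\end{lem}

\begin{proof}
Let $a_\sigma=\sigma^\rot\bar A$. Since $\bar A=P_{2t}Y$ and $Y=\E_\sigma[y_\sigma\sigma]$,
\[
\kappa^2=\En(\bar A,Y)=\E_\sigma\,\En(a_\sigma,y_\sigma).
\]
Let $\varphi_\sigma=P_s\one_{B_\sigma}$. For a function $f$, write $f(e)$ for the mean of its values at the two ends of $e$. The product rule $\partial(fg)(e)=f(e)\,\partial g(e)+g(e)\,\partial f(e)$ gives
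\begin{equation}\label{eq:split}
\En(a_\sigma,y_\sigma)=\sum_e\omega_e\big(1-\varphi_\sigma(e)\big)\,\partial a_\sigma(e)\,\partial y_\sigma(e)
+\langle\Lap a_\sigma,\varphi_\sigma y_\sigma\rangle
-\sum_e\omega_e\,y_\sigma(e)\,\partial a_\sigma(e)\,\partial\varphi_\sigma(e).
\end{equation}

The first term equals
\[
\sum_{(u,v)}\frac{\omega_{uv}}2\big(1-\varphi_\sigma(u)\big)\,\sigma^\rot\Psi(u,v)\,\partial y_\sigma(u,v),
\]
and $1-\varphi_\sigma(u)=\sum_{z\notin B_\sigma}P_s(u,z)$. So its average over $\sigma$ is at most $\int|\sigma^\rot\Psi|\,\mathrm d\nu$.

For the other two terms, note that $\|\varphi_\sigma\|^2\le\pi(B_\sigma)$, and that $\En(\varphi_\sigma)\le\pi(B_\sigma)/s$ by~\eqref{eq:H1}. As $|y_\sigma|\le D/2$, the sum of their absolute values is at most
\[
\frac D2\sqrt{\pi(B_\sigma)}\left(\|\Lap a_\sigma\|+\sqrt{\En(a_\sigma)/s}\right).
\]
By~\eqref{eq:psi}, we have $\E_\sigma\|\Lap a_\sigma\|^2=\|\Lap\bar A\|^2\le\kappa^2/t$ and $\E_\sigma\En(a_\sigma)=\En(\bar A)\le\kappa^2$. Using the Cauchy--Schwarz inequality, \eqref{eq:bad} and $s\le t$, we see that the average of the last display is at most $D\kappa/\sqrt{s\Lambda}=\kappa$.
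\end{proof}

We will apply property (c) through the following standard estimate.

\begin{lem}\label{lem:quadratic}
Let $0\preceq K\preceq I$ be a $D\times D$ matrix. Let $r\colon\{\pm1\}^D\to[0,\Lambda]$ satisfy $\E_\sigma r(\sigma)\le1$. Then
\[
\E_\sigma\big[r(\sigma)\,\sigma^\rot K\sigma\big]\le4\ln\Lambda+2\tr K+4.
\]
\end{lem}

\begin{proof}
Let $X=\sigma^\rot K\sigma/4$, and let $g$ be a standard Gaussian vector in $\R^D$. Since $\cosh\theta\le\ce^{\theta^2/2}$,
\[
\E_\sigma\,\ce^X=\E_g\,\E_\sigma\exp\big(g^\rot K^{1/2}\sigma/\sqrt2\big)\le\E_g\exp\big(g^\rot Kg/4\big)=\det(I-K/2)^{-1/2}\le\ce^{\tr K/2}.
\]
Let $b=\ln\Lambda+\tr K/2$. From $X\le b+\ce^{X-b}$ we get $\E_\sigma[rX]\le b+\Lambda\ce^{-b}\,\E_\sigma\ce^X\le b+1$.
\end{proof}

The local subspace mentioned in the overview comes from the covariance of $A$ under the heat kernel. For vertices $x$ and $z$, define the $D\times D$ matrices
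\[
M_z(x)=\sum_{x'\in V}P_t(x,x')\big(A(x')-\bar A(z)\big)\big(A(x')-\bar A(z)\big)^\rot,\qquad M(z)=M_z(z).
\]
Then $\tr M(z)=(P_t|A|^2)(z)-|\bar A(z)|^2$, so~\eqref{eq:H2} gives
\begin{equation}\label{eq:trace}
\sum_z\pi(z)\tr M(z)=\|A\|^2-\|P_tA\|^2\le2t\kappa^2.
\end{equation}
Because $s$ is much smaller than $t$, the matrices at $u$ and $v$ are close to the matrix at $z$.

\begin{lem}\label{lem:stable}
Let $\eta(u,v,z)=\frac12|M_z(u)-M(z)|+\frac12|M_z(v)-M(z)|$. Then $\int\eta\,\mathrm d\nu\le t/D$.
\end{lem}

\begin{proof}
Let $f$ be a function with values in vectors or matrices, with $|f|\le R$ everywhere, and let $F=P_tf$. By~\eqref{eq:H1}, $\En(F)\le R^2/t$. Property (b), inequality~\eqref{eq:H3} and the bound $\ell_e^2\le s$ give
\[
\int|F(u)-F(z)|^2\,\mathrm d\nu_0\le\frac{2sR^2}{t},\qquad
\int|F(v)-F(u)|^2\,\mathrm d\nu_0\le\frac{sR^2}{t}.
\]
Since $\nu_0$ has mass at most $1$, both $\int|F(u)-F(z)|\,\mathrm d\nu_0$ and $\int|F(v)-F(z)|\,\mathrm d\nu_0$ are at most $3R\sqrt{s/t}$.

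Let $\Gamma=P_t(AA^\rot)$. Then
\[
M_z(x)=\Gamma(x)-\bar A(x)\bar A(z)^\rot-\bar A(z)\bar A(x)^\rot+\bar A(z)\bar A(z)^\rot,
\]
and hence $|M_z(x)-M(z)|\le|\Gamma(x)-\Gamma(z)|+D\,|\bar A(x)-\bar A(z)|$. We apply the previous paragraph to $f=AA^\rot$ with $R=D^2/4$, and to $f=A$ with $R=D/2$. Together with property (a), this gives
\[
\int\eta\,\mathrm d\nu\le3D^2\sqrt{s/t}\le3D^2\ce^{-3L}\le\ce^{-2L}/D\le t/D,
\]
where we used $\ce^L\ge D^4\ge3D^3$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:entropy}]
Let $\lambda=t\kappa^2/L$ and
\[
K(z)=M(z)\big(M(z)+\lambda I\big)^{-1}.
\]
This matrix is a soft projection onto the large eigenvalues of $M(z)$. It satisfies $0\preceq K(z)\preceq I$ and $\tr K(z)\le\tr M(z)/\lambda$. So~\eqref{eq:trace} gives $\sum_z\pi(z)\tr K(z)\le2L$. We also have $\ln\Lambda=8L+2\ln D\le8.5L$ and $L\ge4$. Hence property (c) and Lemma~\ref{lem:quadratic} give
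\begin{equation}\label{eq:info}
\int\sigma^\rot K(z)\,\sigma\,\mathrm d\nu\le4\ln\Lambda+4L+4\le40L.
\end{equation}

We write $\sigma=K(z)\sigma+\zeta$ with $\zeta=(I-K(z))\sigma$, and treat the two parts separately. For the first part, $|K(z)\sigma|^2\le\sigma^\rot K(z)\sigma$. The Cauchy--Schwarz inequality, properties (a) and (b), \eqref{eq:psi} and~\eqref{eq:info} therefore give
\begin{equation}\label{eq:first}
\int\big|(K(z)\sigma)^\rot\Psi(u,v)\big|\,\mathrm d\nu\le\kappa\sqrt{40L}.
\end{equation}

For the second part, let $e=\{u,v\}$. Since $\bar A=P_tA$ and the rows of $P_t$ sum to $1$,
\[
\zeta^\rot\Psi(u,v)=\frac1{\ell_e}\sum_x\big(P_t(v,x)-P_t(u,x)\big)\,\zeta^\rot\big(A(x)-\bar A(z)\big).
\]
By the Cauchy--Schwarz inequality with respect to $\mu_e$, and since $|\zeta|^2\le D$,
\[
\big(\zeta^\rot\Psi(u,v)\big)^2\le J_e\cdot\zeta^\rot\,\frac{M_z(u)+M_z(v)}2\,\zeta
\le J_e\big(\zeta^\rot M(z)\,\zeta+D\,\eta(u,v,z)\big).
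\]
Moreover $I-K(z)=\lambda(M(z)+\lambda I)^{-1}$, so
\[
\zeta^\rot M(z)\,\zeta=\lambda^2\,\sigma^\rot M(z)\big(M(z)+\lambda I\big)^{-2}\sigma\le\lambda\,\sigma^\rot K(z)\,\sigma.
\]
By Lemma~\ref{lem:time} and properties (a) and (b), we have $\int J_e\,\mathrm d\nu\le d/t$. Combining this with~\eqref{eq:info}, Lemma~\ref{lem:stable} and $\kappa\ge1$, we obtain
\begin{equation}\label{eq:second}
\int\big|\zeta^\rot\Psi(u,v)\big|\,\mathrm d\nu\le\sqrt{\frac dt}\cdot\sqrt{40L\lambda+t}\le\kappa\sqrt{41d}.
\end{equation}

Lemma~\ref{lem:discard}, \eqref{eq:first} and~\eqref{eq:second} now give $\kappa\le1+\sqrt{40L}+\sqrt{41d}$. Hence
\[
\En(P_tY)=\kappa^2\le3(1+40L+41d)\le123(L+d).\qedhere
\]
\end{proof}

\subsection{Analysis of the construction for quality $1+\eps$}

\begin{proof}[Proof of Lemma~\ref{lem:code}]
Fix $\tau\in\{\pm1\}^D$. By Hoeffding's inequality, at most a $2\ce^{-D/8}$ fraction of the vectors $\sigma\in\{\pm1\}^D$ satisfy $|\sigma^\rot\tau|>D/2$. Choosing vectors greedily, we obtain a set $\mathcal C\subseteq\{\pm1\}^D$ with $|\mathcal C|\ge\ce^{D/8}/2$, such that $|\sigma^\rot\tau|\le D/2$ for all distinct $\sigma,\tau\in\mathcal C$. Let
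\[
T=[D]\times\{\pm1\},\qquad S_\sigma=\{(i,\sigma_i):\ i\in[D]\}.
\]

Let $\gamma$ be the standard Gaussian density on $\R^D$. Given $\mathcal A\subseteq\mathcal C$, the hyperplanes $\{\xi:\tau^\rot\xi=0\}$ with $\tau\in\mathcal A$ divide $\R^D$ into cones. These cones are the non-terminal vertices of $G_{\mathcal A}$. Two cones with a common facet $F$ are joined by an edge of capacity $(\sqrt D/2)\int_F\gamma$. The terminal $(i,b)$ is joined to the cone $C$ by an edge of capacity $\int_C(b\,\xi_i)_+\,\gamma(\xi)\,\mathrm d\xi$.

Consider a cut that separates $S_\sigma$ from the other terminals. Let $X$ be the union of the cones on the side of $S_\sigma$. The terminals $(i,\sigma_i)$ and $(i,-\sigma_i)$ together contribute
\[
\int_{\R^D\setminus X}(\sigma_i\xi_i)_+\,\gamma+\int_X(-\sigma_i\xi_i)_+\,\gamma=\frac1{\sqrt{2\pi}}-\int_X\sigma_i\xi_i\,\gamma.
\]
So the capacity of the cut is
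\begin{equation}\label{eq:gausscut}
a-\int_X(\sigma^\rot\xi)\,\gamma+\frac{\sqrt D}2\int_{\partial X}\gamma.
\end{equation}

If $\sigma\in\mathcal A$, we may take $X=\{\xi:\sigma^\rot\xi>0\}$. The two integrals in~\eqref{eq:gausscut} are then $\sqrt D/\sqrt{2\pi}$ and $1/\sqrt{2\pi}$. The capacity is therefore $(1-1/(2\sqrt D))\,a$.

Now let $\sigma\in\mathcal C\setminus\mathcal A$. For any union of cones $X$, the outer unit normal $\mathbf n$ on $\partial X$ is $\pm\tau/\sqrt D$ for some $\tau\in\mathcal A$, so $|\sigma^\rot\mathbf n|\le\sqrt D/2$. Since $(\sigma^\rot\xi)\,\gamma=-\operatorname{div}(\gamma\sigma)$, the divergence theorem gives
\[
\int_X(\sigma^\rot\xi)\,\gamma=-\int_{\partial X}(\sigma^\rot\mathbf n)\,\gamma\le\frac{\sqrt D}2\int_{\partial X}\gamma.
\]
Hence~\eqref{eq:gausscut} is at least $a$, with equality for $X=\emptyset$.
\end{proof}

\end{document}
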